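\documentclass[11pt,leqno]{article}
\usepackage{amssymb,amsmath,amsthm}
\allowdisplaybreaks

\def\rr{{\mathbb R}}
\def\zz{{\mathbb Z}}
\def\nn{{\mathbb N}}
\def\cc{{\mathbb C}}
\def\cx{{\mathcal X}}
\def\ce{{\mathcal E}}
\def\cf{{\mathcal F}}
\def\ch{{\mathcal H}}
\def\ez{\epsilon}
\def\ls{\lesssim}
\def\gs{\gtrsim}
\DeclareMathOperator{\Lip}{Lip}
\DeclareMathOperator{\LIP}{LIP}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\re}{Re}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}{Lemma}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem{cor}{Corollary}[section]
\theoremstyle{definition}
\newtheorem{rem}{Remark}[section]
\newtheorem{defn}{Definition}[section]
\numberwithin{equation}{section}

\begin{document}

\title{\Large\bf Gaussian Upper Bounds on Spaces of Homogeneous Type
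Force Differentiability and Rectifiability
\footnotetext{{\it 2020 Mathematics Subject Classification}.
Primary 35K08; Secondary 28A75, 30L99, 35P20, 42B30.
\endgraf{\it Key words and phrases.} Space of homogeneous type, heat kernel,
Gaussian upper bound, finite propagation speed, Schr\"odinger operator,
Lipschitz differentiability space, rectifiability, Weyl's law.}}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{center}
\begin{minipage}{12.5cm}\small
\noindent{\bf Abstract.}
Let $\cx$ be a space of homogeneous type and $L$ a nonnegative self-adjoint
operator on $L^2(\cx)$ whose heat kernel has a Gaussian upper bound. This is the
usual hypothesis in the theory of Hardy spaces associated with operators. We show
that it is a strong geometric restriction, even when no positivity, continuity,
conservation property or lower bound is assumed. If $\cx$ has bounded turning,
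then Lipschitz maps from $\cx$ to Banach spaces with the Radon--Nikod\'ym property
are differentiable almost everywhere in the sense of Cheeger, and $L$ has a
uniformly elliptic principal symbol. Polynomial decay of any order greater than
two suffices for this, and order two does not. If $\cx\subset\rr^N$ has positive
and finite $s$-dimensional Hausdorff measure, then finite propagation speed and
the eigenvalue bound $N(\lambda)=O(\lambda^{s/2})$ already imply that $s$ is an
integer and $\cx$ is rectifiable. This fails if a logarithmic loss is allowed,
and it leads to a characterization of rectifiable sets by Gaussian upper bounds.
In particular, no Ahlfors regular set of non-integer dimension in $\rr^N$ carries
a self-adjoint operator with Gaussian upper bounds.
\end{minipage}
\end{center}

\section{Introduction}\label{s1}

Hardy spaces on a space of homogeneous type $(\cx,d,\mu)$ arise in two ways. The
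real variable theory of Coifman and Weiss \cite{cw} needs only a doubling measure.
The other theory starts from an operator; see \cite{dz} for Schr\"odinger
operators and \cite{dy,hlmmy} for general ones. Yang and Zhou \cite{yz} joined the
two. They constructed localized Hardy spaces $H^1_\rho(\cx)$ on RD-spaces and
identified them with the Hardy spaces of Schr\"odinger operators on Euclidean
spaces, weighted Euclidean spaces, Heisenberg groups and nilpotent Lie groups.
Their real variable theory covers fractals, but all four of these applications
live on manifolds.

The same gap appears throughout the subject. Many theorems on Hardy spaces and
spectral multipliers, for example in \cite{dos,hlmmy}, are stated for an arbitrary
space of homogeneous type and an arbitrary nonnegative self-adjoint operator $L$
such that the kernel of $e^{-tL}$ satisfies
\begin{equation}\label{1.1}
|p_t(x,y)|\le\frac{C}{\mu(B(x,\sqrt t))}\exp\Big\{-\frac{d(x,y)^2}{Ct}\Big\}.
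\end{equation}
To know the scope of such theorems, one has to know which spaces carry such an
operator, and how far it can be from a Schr\"odinger operator.

A great deal is known when $L$ generates a diffusion and the Gaussian bound is
two-sided. A Poincar\'e inequality then holds \cite{sc92,st}, and so Lipschitz
functions are differentiable almost everywhere by Cheeger's theorem \cite{ch}.
Cheeger and Kleiner \cite{ck} extended that theorem to Banach space targets; for
criteria for differentiability see \cite{ke,ba,bl,eb}. The energy of the diffusion
is compared with the differentiable structure in \cite{kz,em}. For divergence form
operators on $\rr^N$, ter Elst, Robinson and Zhu \cite{erz} characterized strong
ellipticity by lower bounds for $p_t$. Azzam \cite{az} proved that, for integers
$k\ge2$, Ahlfors $k$-regular subsets of $\rr^N$ with a $(1,k)$-Poincar\'e
inequality are uniformly rectifiable. On the side of fractals, Lee \cite{le}
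deduced infinite propagation speed from a sub-Gaussian lower bound.

These results on heat kernels and rectifiability start from a Markovian energy,
together with a lower bound for the kernel or a Poincar\'e inequality. Under
\eqref{1.1} alone none of this is available. The kernel may be complex and
discontinuous, and $e^{-tL}1$ need not be $1$. Since \eqref{1.1} survives
conjugation by any measurable function of modulus one, the form domain of $L$ need
not contain a single nonzero Lipschitz function.

In this paper we show that the upper bound by itself forces a first order calculus
on $\cx$. The results are arranged as follows.

In Section \ref{s2} we attach to $L$ a symbol $\Gamma$, a nonnegative quadratic
form on Lipschitz functions with values in $L^\infty(\cx)$ (see Proposition
\ref{p2.1}). It is the limit of the double commutators $[f,[f,e^{-tL}]]/(2t)$. With
this symbol, $L$ obeys the IMS localization formula, which is familiar for
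Schr\"odinger operators \cite{si}.

In Section \ref{s3} we prove that, if $\cx$ has bounded turning (for instance, if
it is a length space), then the conclusions of Cheeger and of Cheeger and Kleiner
hold on $\cx$, and $\Gamma$ is given by a bounded, uniformly elliptic matrix (see
Theorem \ref{t3.1}). This is a converse to Aronson's estimate \cite{ar}, in which
neither the operator nor the space is assumed to have any differential structure.
The substitute for the Poincar\'e inequality is Proposition \ref{p3.1}. It says that
on small balls around almost every point, a Lipschitz function with small symbol
takes only boundedly many values, up to a small error.

In Section \ref{s4} we consider $s$-dimensional measures on $\rr^N$, without any
doubling or connectedness. We prove that finite propagation speed and the bound
$N(\lambda)\le C\lambda^{s/2}$ on the number of eigenvalues, with any constant $C$,
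force $s$ to be an integer and the measure to be rectifiable (see Theorem
\ref{t4.1}). The order of growth that Berry \cite{be} proposed for fractal
resonators is known to fail for the standard fractal Laplacians \cite{kl}. By
Theorem \ref{t4.1}, it fails for every wave equation with finite speed on an
unrectifiable set. We then characterize the rectifiable sets as the subsets of sets
that carry a Gaussian heat kernel (see Theorem \ref{t4.2}). The proof relies on a
theorem of De Philippis and Rindler \cite{dr} and on the Besicovitch--Federer
projection theorem.

In Section \ref{s5} we apply these results to Ahlfors regular sets and to doubling
measures in $\rr^N$. We also show by examples that the decay exponent in Theorem
\ref{t3.1} is sharp, and that Theorem \ref{t4.1} fails if the eigenvalue bound is
weakened by a suitable power of $\log\lambda$. For abstract metric spaces our
conditions are necessary ones; we obtain a converse only in $\rr^N$.

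We close with some notation. The letters $C$ and $c$ stand for positive constants
that may change between occurrences, while numbered constants are fixed. We write
$a\ls b$ for $a\le Cb$, and $a\sim b$ for $a\ls b\ls a$. Balls are open,
$V_r(x)\equiv\mu(B(x,r))$, $\chi_E$ is the indicator function of $E$, and $m_E(f)$
is the $\mu$-average of $f$ over $E$. A bounded function is identified with the
operator of multiplication by it.

\section{Preliminaries}\label{s2}

In this section $(\cx,d)$ is a separable metric space, $\mu$ is a Borel measure
that is finite on bounded sets, and $L$ is a nonnegative self-adjoint operator on
the complex space $L^2(\cx)$. We set $P_t\equiv e^{-tL}$, $\cf\equiv D(L^{1/2})$,
$\ce(u,v)\equiv\langle L^{1/2}u,L^{1/2}v\rangle$ and $\ce(u)\equiv\ce(u,u)$.

Lipschitz functions are real valued unless a target is named, and $\Lip_b(\cx)$ is
the space of the bounded ones. The Lipschitz constant of a map $f$ is $\LIP(f)$,
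and
$$\Lip f(x)\equiv\limsup_{y\to x}\frac{|f(y)-f(x)|}{d(x,y)},$$
with the value $0$ at isolated points.

\subsection{Spaces and heat kernels}

\begin{defn}\label{d2.1}
(i) We call $\cx$ a {\it space of homogeneous type} if it is complete and has more
than one point, balls have positive measure, and $\mu$ is doubling. We then fix
$C_1\ge1$ and $n>0$ such that
\begin{equation}\label{2.1}
V_R(x)\le C_1(R/r)^nV_r(y)\qquad\text{for } y\in B(x,R)\text{ and } 0<r\le R.
\end{equation}

(ii) We say that $\cx$ has {\it bounded turning} if there is $K\ge1$ such that any
two points $x,y$ lie in a connected set of diameter at most $Kd(x,y)$.
\end{defn}

Length spaces have bounded turning. So do the Sierpi\'nski gasket, the
Sierpi\'nski carpet and the von Koch curve with the Euclidean metric.

\begin{defn}\label{d2.2}
(i) Let $\cx$ be a space of homogeneous type and $\delta>0$. We say that $L$
satisfies $({\rm H}_\delta)$ if, for $0<t\le1$, $P_t$ has a kernel such that, almost
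everywhere,
\begin{equation}\label{2.2}
|p_t(x,y)|\le\frac{C_0}{V_{\sqrt t+d(x,y)}(x)}
\Big[\frac{\sqrt t}{\sqrt t+d(x,y)}\Big]^\delta .
\end{equation}

(ii) We say that $L$ satisfies the {\it Davies--Gaffney estimate} (DG) if there is
$C$ such that $\|\chi_EP_t\chi_F\|\le C\exp\{-\dist(E,F)^2/(Ct)\}$ for all Borel
sets $E,F$ and all $t>0$.

(iii) We say that $L$ is {\it of second order}, with constant $\Lambda$, if for all
$f,g,h\in\Lip_b(\cx)$,
\begin{align*}
\|[f,[g,P_t]]\|&\le2\Lambda t\LIP(f)\LIP(g)&&\text{for } 0<t\le1,\\
\|[h,[f,[g,P_t]]]\|&=o(t)&&\text{as } t\to0.
\end{align*}
\end{defn}

By \eqref{2.1}, the bound \eqref{1.1} implies $({\rm H}_\delta)$ for every $\delta$.
Condition \eqref{2.2} is the size condition for approximations of the identity in
\cite[Definition 2.3]{yz}, imposed on the family $\{e^{-t^2L}\}$. Condition (DG) is
equivalent to finite propagation speed for $\cos(t\sqrt L)$; see
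\cite[Section 3]{cs}.

\begin{lem}\label{l2.1}
{\rm(i)} If $L$ satisfies $({\rm H}_\delta)$ with $\delta>2$, then $L$ is of second
order with the constant
\begin{equation}\label{2.3}
\Lambda\equiv\sup_{0<t\le1}\ \operatorname*{ess\,sup}_{x}\ \frac1{2t}
\int_\cx d(x,y)^2|p_t(x,y)|\,d\mu(y),
\end{equation}
which is bounded in terms of $C_0$, $C_1$, $n$ and $\delta$.

{\rm(ii)} If $L$ satisfies {\rm(DG)}, then $L$ is of second order.
\end{lem}

\begin{proof}
(i) The integral of $|p_t(x,\cdot)|$ over $B(x,\sqrt t)$ is $\ls1$, and its integral
over $B(x,2^j\sqrt t)\setminus B(x,2^{j-1}\sqrt t)$ is $\ls2^{-j\delta}$. Hence
$\Lambda\ls\sum_{j\ge0}2^{j(2-\delta)}$. Taking a commutator with $f$ multiplies a
kernel by $f(x)-f(y)$, and $|p_t|$ is symmetric. Schur's test therefore gives the
first estimate. It also bounds the triple commutator by a constant times
$t\sum_{j\ge0}2^{j(2-\delta)}\min\{1,2^j\sqrt t\}$, which is $o(t)$.

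(ii) We use exponential weights, as in Davies' method \cite{da}. Let
$\psi\in\Lip_b(\cx)$ with $\LIP(\psi)\le3/\sqrt t$, and set
$E_j\equiv\{j\le\psi<j+1\}$. Then $\dist(E_i,E_j)\ge(|i-j|-1)\sqrt t/3$, and so
$$\|\chi_{E_i}e^\psi P_te^{-\psi}\chi_{E_j}\|\ls e^{|i-j|}e^{-c|i-j|^2}.$$
Summing along diagonals gives $\|e^\psi P_te^{-\psi}\|\ls1$. Now let $f,g,h$ be
bounded and $1$-Lipschitz, and set $\Psi_z\equiv z_1f+z_2g+z_3h$. The entire
function $z\mapsto e^{\Psi_z}P_te^{-\Psi_z}$ has norm $\ls1$ when all
$|z_i|\le t^{-1/2}$. Its mixed derivatives at $0$ are the iterated commutators. By
Cauchy's estimates, the double commutator has norm $\ls t$ and the triple one has
norm $\ls t^{3/2}$.
\end{proof}

We also need a standard covering fact.

\begin{lem}\label{l2.2}
Let $f:\cx\to\rr^m$ be Lipschitz and $a>0$. Then $\{\Lip f<a\}$ is covered by
countably many Borel sets on each of which $f$ is $a$-Lipschitz.
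\end{lem}

\begin{proof}
Let $Z_j$ be the set of $x$ such that $|f(y)-f(x)|\le a\,d(x,y)$ for all
$y\in B(x,1/j)$. These sets are closed and cover $\{\Lip f<a\}$. Split $Z_j$ into
countably many Borel sets of diameter less than $1/j$.
\end{proof}

\subsection{The symbol of an operator of second order}

\begin{prop}\label{p2.1}
Let $L$ be of second order with constant $\Lambda$. Then there is a symmetric
bilinear map $\Gamma:\Lip_b(\cx)\times\Lip_b(\cx)\to L^\infty(\cx;\rr)$ with the
following properties, where $\Gamma(f)\equiv\Gamma(f,f)$.

{\rm(i)} If $f\in\Lip_b(\cx)$ and $u\in\cf$, then $fu\in\cf$. If $u\in D(L)$, then
\begin{equation}\label{2.4}
\ce(fu)=\int_\cx\Gamma(f)|u|^2\,d\mu+\int_\cx f^2\re(\bar u\,Lu)\,d\mu .
\end{equation}

{\rm(ii)} If $f_j\to f$ pointwise and $\sup_j(\|f_j\|_\infty+\LIP(f_j))<\infty$,
then $\Gamma(f_j,g)\to\Gamma(f,g)$ in the weak $*$ topology of $L^\infty(\cx)$.

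{\rm(iii)} If $\Phi\in C^1(\rr^m)$ and $f=(f_1,\dots,f_m)$ with $f_i\in\Lip_b(\cx)$,
then $\Gamma(\Phi(f),g)=\sum_i\partial_i\Phi(f)\,\Gamma(f_i,g)$.

{\rm(iv)} If $f$ is constant on a Borel set $Z$, then $\Gamma(f,g)=0$ almost
everywhere on $Z$.

{\rm(v)} $0\le\Gamma(f)\le\Lambda(\Lip f)^2$ almost everywhere.

{\rm(vi)} If $u,v\in\cf$ are supported in sets at a positive distance from each
other, then $\ce(u,v)=0$.
\end{prop}

\begin{proof}
Set $\ce_t(u,v)\equiv t^{-1}\langle(I-P_t)u,v\rangle$. By the spectral theorem,
$\ce_t(u)$ is nonnegative and increases as $t\downarrow0$. Its limit is $\ce(u)$ if
$u\in\cf$, and $\infty$ otherwise. The operator
$G_t(f,g)\equiv(2t)^{-1}[f,[g,P_t]]$ is self-adjoint and is symmetric in $f$ and
$g$. Expanding the commutators gives
\begin{equation}\label{2.5}
\ce_t(fu,gv)+\ce_t(gu,fv)-\ce_t(u,fgv)-\ce_t(fgu,v)=2\langle G_t(f,g)u,v\rangle .
\end{equation}

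We first show that $\cf$ is stable under multiplication by $f$. Let $u\in\cf$ and
$q_t(\sigma)\equiv\ce_t(e^{i\sigma f}u)$ for $\sigma\in\rr$. Then
$q_t''(\sigma)=2\langle G_t(f,f)e^{i\sigma f}u,e^{i\sigma f}u\rangle$. Hence, for
$\tau>0$,
\begin{equation}\label{2.6}
q_t(\tau)+q_t(-\tau)=2\ce_t(u)+2\int_{-\tau}^\tau(\tau-|\sigma|)
\langle G_t(f,f)e^{i\sigma f}u,e^{i\sigma f}u\rangle\,d\sigma .
\end{equation}
Both terms on the left are nonnegative. Taking $\tau=1$ and letting $t\to0$, we see
that $e^{\pm if}u\in\cf$ and
$\ce(u\sin f)\le\ce(u)+\Lambda\LIP(f)^2\|u\|_2^2$. Applying this to
$\arcsin(f/(2\|f\|_\infty))$ in place of $f$, we obtain $fu\in\cf$ and
\begin{equation}\label{2.7}
\ce(fu)\le4\|f\|_\infty^2\,\ce(u)+2\Lambda\LIP(f)^2\|u\|_2^2 .
\end{equation}

Consequently the left side of \eqref{2.5} converges as $t\to0$ for all $u,v\in\cf$.
The operators $G_t(f,g)$ are uniformly bounded, so they converge weakly. By the
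bound for triple commutators, the limit commutes with $\Lip_b(\cx)$, and hence with
all bounded Borel functions. Since $L^\infty(\cx)$ is a maximal abelian algebra on
$L^2(\cx)$, the limit is multiplication by a real function $\Gamma(f,g)$. We have
\begin{equation}\label{2.8}
\|\Gamma(f,g)\|_\infty\le\Lambda\LIP(f)\LIP(g)
\end{equation}
and, for $u,v\in\cf$,
\begin{equation}\label{2.9}
\ce(fu,gv)+\ce(gu,fv)-\ce(u,fgv)-\ce(fgu,v)=2\int_\cx\Gamma(f,g)u\bar v\,d\mu .
\end{equation}
The choice $g=f$, $v=u$ gives (i). For (vi), take $f=g$ equal to $1$ on the support
of $u$ and to $0$ on the support of $v$.

To prove (ii), we may assume that $f=0$. For each $w\in\cf$, the sequence $f_jw$
tends to $0$ in $L^2(\cx)$ and is bounded in $\cf$ by \eqref{2.7}. So it tends to
$0$ weakly in $\cf$. By \eqref{2.9}, $\int\Gamma(f_j,g)u\bar v\,d\mu\to0$ for all
$u,v\in\cf$. The products $u\bar v$ are dense in $L^1(\cx)$, and (ii) follows from
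\eqref{2.8}.

The identity $[fh,T]=f[h,T]+[f,T]h$, with $T=[g,P_t]$, yields
$\Gamma(fh,g)=f\Gamma(h,g)+h\Gamma(f,g)$. Also $\Gamma(1,g)=0$. This proves (iii)
for polynomials. The general case follows from \eqref{2.8}, by approximating $\Phi$
in $C^1$ on a cube that contains the range of $f$.

For (iv), we may assume that $f=0$ on $Z$. Choose $\Phi_j\in C^1(\rr)$ converging
uniformly to the identity, with $0\le\Phi_j'\le1$ and $\Phi_j'(0)=0$. By (iii),
$\Gamma(\Phi_j(f),g)=0$ almost everywhere on $Z$, and we pass to the limit by (ii).

It remains to prove (v). Letting $t\to0$ in \eqref{2.6} gives
$0\le\ce(u)+\tau^2\int\Gamma(f)|u|^2\,d\mu$ for all $\tau>0$ and $u\in\cf$. Thus
$\Gamma(f)\ge0$. If $f$ is $a$-Lipschitz on a Borel set $Z$, let $\tilde f$ be a
bounded $a$-Lipschitz extension of $f|_Z$. By (iv) and \eqref{2.8},
$\Gamma(f)=\Gamma(\tilde f)\le\Lambda a^2$ almost everywhere on $Z$. Lemma
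\ref{l2.2}, used for all rational $a>0$, now gives (v).
\end{proof}

By (iv), $\Gamma$ extends to unbounded Lipschitz functions by truncation, and we use
this extension without comment. Properties (ii) and (iii) say that
$\Gamma(\cdot,g)$ is a derivation in the sense of Weaver \cite{we}.

\section{Differentiability of Lipschitz maps}\label{s3}

The aim of this section is the following theorem.

\begin{thm}\label{t3.1}
Let $\cx$ be a space of homogeneous type with bounded turning. Suppose that some
nonnegative self-adjoint operator $L$ on $L^2(\cx)$ satisfies $({\rm H}_\delta)$
with $\delta>2$. Then there are a constant $C$, depending only on
$C_0,C_1,n,\delta$ and $K$, countably many disjoint Borel sets $U_j$ covering almost
all of $\cx$, and Lipschitz maps $\varphi_j:\cx\to\rr^{k_j}$ with $1\le k_j\le C$,
such that the following hold.

{\rm(i)} Let $F$ be a Lipschitz map from $\cx$ to a real Banach space $Y$ with the
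Radon--Nikod\'ym property. Then, for almost every $x\in U_j$, there is a unique
linear map $DF(x):\rr^{k_j}\to Y$ such that
$$\|F(y)-F(x)-DF(x)(\varphi_j(y)-\varphi_j(x))\|=o(d(x,y))\qquad\text{as } y\to x.$$

{\rm(ii)} There is a measurable field $A$ of real symmetric matrices, of size $k_j$
on $U_j$, such that for all $f\in\Lip_b(\cx)$ and $u\in D(L)$,
$$C^{-1}(\Lip f)^2\le\langle A\,Df,Df\rangle\le C(\Lip f)^2\qquad
\text{almost everywhere},$$
$fu\in\cf$, and
$$\ce(fu)=\int_\cx\langle A\,Df,Df\rangle|u|^2\,d\mu
+\int_\cx f^2\re(\bar u\,Lu)\,d\mu .$$
\end{thm}

\begin{rem}\label{r3.1}
(i) The last expression is the energy of a degenerate Schr\"odinger operator with
weight $|u|^2$ and potential $\re(Lu/u)$. Its coefficient matrix is uniformly
elliptic and does not depend on $u$.

(ii) By the work of Bate and Li \cite{bl} and Eriksson-Bique \cite{eb}, a complete
space with the property in Theorem \ref{t3.1}(i) is covered, up to a null set, by
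countably many bi-Lipschitz images of subsets of doubling spaces with local
Poincar\'e inequalities. So this too is a consequence of the upper bound.
\end{rem}

For the rest of the section, $\cx$ is a space of homogeneous type, $L$ satisfies
$({\rm H}_\delta)$ with $\delta>2$, and $\Lambda$ is as in \eqref{2.3}. Bounded
turning is not used before Lemma \ref{l3.2}. We start with a Faber--Krahn
inequality. Its usual derivation from the on-diagonal bound (compare \cite{gr})
needs no positivity.

\begin{lem}\label{l3.1}
Let $B$ be a ball of radius $r\le1$, and let $v\in\cf$ vanish outside a Borel set
$S\subset B$. Then
$$\|v\|_2^2\ls\Big[\frac{\mu(S)}{\mu(B)}\Big]^{2/n}\big(r^2\ce(v)+\|v\|_2^2\big).$$
\end{lem}

\begin{proof}
Let $\theta\equiv\mu(S)/\mu(B)$, which we may assume to be positive, and let
$0<t\le r^2$. By \eqref{2.1} and \eqref{2.2},
$|p_t|\le C_0C_1(r/\sqrt t)^n/\mu(B)$ on $B\times B$. Since
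$\|v\|_1^2\le\mu(S)\|v\|_2^2$,
$$\|v\|_2^2\le t\,\ce(v)+\langle P_tv,v\rangle
\le t\,\ce(v)+C_0C_1(r/\sqrt t)^n\theta\|v\|_2^2 .$$
If $2C_0C_1\theta\le1$, take $t=r^2(2C_0C_1\theta)^{2/n}$. Otherwise the claim is
trivial.
\end{proof}

We call $x\in\cx$ {\it regular} if there is $u\in D(L)$ such that
\begin{equation}\label{3.1}
e(r)\equiv m_{B(x,r)}\Big(\big||u|^2-1\big|+r^2|u\,Lu|\Big)\to0\qquad\text{as } r\to0.
\end{equation}
Almost every point is regular. Indeed, let $\{u_i\}\subset D(L)$ be dense in
$L^2(\cx)$. The sets $\{u_i\ne0\}$ cover almost all of $\cx$, and \eqref{3.1} holds
with $u=u_i/u_i(x)$ at each common Lebesgue point $x$ of $|u_i|^2$ and
$|u_i\,Lu_i|$ at which $u_i(x)\ne0$. Near a regular point, $u$ will play the role
that the constant function plays for a diffusion.

The next proposition is the main step. It is essential that $M$ does not depend on
$\ez$, and that $r_0$ does not depend on $f$.

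\begin{prop}\label{p3.1}
There is $M\in\nn$, depending only on $C_0,C_1,n$ and $\delta$, with the following
property. For each $\ez\in(0,1)$ there is $\eta>0$, depending only on $\ez$ and
these constants, and for each regular point $x$ there is $r_0=r_0(x,\ez)>0$, such
that if $r\le r_0$, $f$ is $1$-Lipschitz and
$$m_{B(x,2r)}(\Gamma(f))\le\eta,$$
then $f(B(x,r))$ is covered by $M$ intervals of length $4\ez r$.
\end{prop}

\begin{proof}
Let $u$ and $e$ be as in \eqref{3.1}, let $r\le1$ and set $B^*\equiv B(x,2r)$. Fix
$y\in B(x,r)$, and define
$$\sigma(z)\equiv\max\{d(y,z),\ \ez^{-1}|f(z)-f(y)|\},\qquad r_j\equiv2^{-j}r,
\qquad S_j\equiv\{\sigma<r_j\}.$$
We show that $S_0$ fills a fixed portion of $B^*$. To do so, we apply to the sets
$S_j$ the iteration by which a Faber--Krahn inequality bounds the volume of balls
from below \cite{ca}.

Since $B(y,\ez r_j)\subset S_j\subset B(y,r_j)\subset B^*$, the numbers
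$a_j\equiv\mu(S_j)/V_{r_j}(y)$ satisfy
\begin{equation}\label{3.2}
C_1^{-1}\ez^n\le a_j\le1\qquad\text{for all } j\ge0 .
\end{equation}
At each point $\sigma$ equals $d(y,\cdot)$ or $\pm\ez^{-1}(f-f(y))$. By Proposition
\ref{p2.1}(iv) and (v), we therefore have, almost everywhere,
$$\Gamma(\sigma)\le\Lambda+\ez^{-2}\Gamma(f)\qquad\text{and}\qquad
\Gamma(\sigma)\le\Lambda\ez^{-2}.$$
The function $\phi\equiv\min\{1,(2-2\sigma/r_j)_+\}$ equals $1$ on $S_{j+1}$ and
vanishes outside $S_j$, and $\Gamma(\phi)\le4r_j^{-2}\Gamma(\sigma)\chi_{S_j}$. Hence
\eqref{2.4} gives
\begin{align*}
r_j^2\ce(\phi u)+\|\phi u\|_2^2
&\le\int_{S_j}\big([4\Gamma(\sigma)+1]|u|^2+r_j^2|u\,Lu|\big)\,d\mu\\
&\ls\mu(S_j)+\ez^{-2}[\eta+e(2r)]\mu(B^*).
\end{align*}
On the other hand, $\|\phi u\|_2^2\ge\mu(S_{j+1})-e(2r)\mu(B^*)$. We apply Lemma
\ref{l3.1} to $\phi u$ with $S=S_j$ and $B=B(y,r_j)$, and divide by
$V_{r_{j+1}}(y)$. By \eqref{2.1}, this yields
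\begin{equation}\label{3.3}
a_{j+1}\le C_2a_j^{1+2/n}+C_22^{jn}\ez^{-2}[\eta+e(2r)],
\end{equation}
where $C_2$ depends only on $C_0,C_1,n$ and $\delta$.

Choose $J\in\nn$ with $2^{-J}<C_1^{-1}\ez^n$. Then choose $\eta$ so that
$2C_22^{Jn}\ez^{-2}\eta\le C_1^{-1}\ez^n/4$, and $r_0\le1$ so that $e(2r)\le\eta$ for
$r\le r_0$. By \eqref{3.2}, the last term of \eqref{3.3} is at most $a_j/4$ for
$j<J$. Set $a_*\equiv(4C_2)^{-n/2}$. If $a_0\le a_*$, then \eqref{3.3} and induction
give $a_{j+1}\le a_j/2$ for all $j<J$. Thus $a_J\le2^{-J}$, which contradicts
\eqref{3.2}. Hence $a_0>a_*$, and
$$\mu\big(\{z\in B^*:\ |f(z)-f(y)|<\ez r\}\big)\ge\mu(S_0)
\ge a_*2^{-n}C_1^{-1}\mu(B^*).$$

This holds for every $y\in B(x,r)$. If the values $f(y_i)$ are at least $2\ez r$
apart, the corresponding sets on the left are disjoint. So there are at most
$M\equiv\lceil2^nC_1/a_*\rceil$ such values, and the intervals of length $4\ez r$
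centered at a maximal family of them cover $f(B(x,r))$.
\end{proof}

From now on in this section, $\cx$ has bounded turning.

\begin{lem}\label{l3.2}
For each $\ez\in(0,1)$ there is $\eta>0$, depending only on $\ez,C_0,C_1,n,\delta$
and $K$, with the following property. For each regular point $x$ there is $r_1>0$
such that, if $0<d(x,y)\le r_1$, $f$ is $1$-Lipschitz and
$m_{B(x,4Kd(x,y))}(\Gamma(f))\le\eta$, then $|f(y)-f(x)|\le\ez\,d(x,y)$.
\end{lem}

\begin{proof}
Let $r\equiv2Kd(x,y)$. The points $x$ and $y$ lie in a connected subset of $B(x,r)$,
so $f(B(x,r))$ contains the interval between $f(x)$ and $f(y)$. Now apply
Proposition \ref{p3.1} with $\ez/(8KM)$ in place of $\ez$.
\end{proof}

\begin{lem}\label{l3.3}
Let $c_0$ be the number $\eta$ of Lemma \ref{l3.2} for $\ez=1/2$.

{\rm(i)} For every Lipschitz function $f$, $\Gamma(f)\ge c_0(\Lip f)^2$ almost
everywhere.

{\rm(ii)} For all $f_1,\dots,f_m\in\Lip_b(\cx)$, the matrix $(\Gamma(f_i,f_j))_{i,j}$
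has rank at most $\Lambda/c_0$ almost everywhere.
\end{lem}

\begin{proof}
(i) Let $a>0$ be rational and let $Z$ be one of the sets given by Lemma \ref{l2.2}.
Let $\tilde f$ be an $a$-Lipschitz extension of $f|_Z$. Almost every $x\in Z$ is
regular, is a density point of $Z$ and is a Lebesgue point of $\Gamma(\tilde f)$
with $\Gamma(\tilde f)(x)=\Gamma(f)(x)$. At such a point, \eqref{2.1} gives
$\dist(y,Z)=o(d(x,y))$, and hence $\Lip f(x)=\Lip\tilde f(x)$. Lemma \ref{l3.2},
applied to $\tilde f/a$, shows that
$$\Gamma(f)(x)<c_0a^2\quad\Longrightarrow\quad\Lip f(x)\le a/2 .$$
Discard the exceptional null sets for all $a$ and $Z$. If $x$ remains and
$\Lip f(x)>0$, choose a rational $a$ with $\Lip f(x)<a<2\Lip f(x)$. Then
$\Gamma(f)(x)\ge c_0a^2\ge c_0[\Lip f(x)]^2$.

(ii) Let $f\equiv(f_1,\dots,f_m)$ and $G\equiv(\Gamma(f_i,f_j))_{i,j}$. The operator
$\sum_iG_t(f_i,f_i)$ has the kernel $(2t)^{-1}|f(x)-f(y)|^2p_t(x,y)$. If $f$ is
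$a$-Lipschitz on a Borel set $Z$, then Schur's test and \eqref{2.3} bound the
compression of this operator to $L^2(Z)$ by $\Lambda a^2$. Letting $t\to0$ and using
Lemma \ref{l2.2}, we get $\tr G\le\Lambda(\Lip f)^2$ almost everywhere.

By compactness of the unit sphere, $\Lip f=\sup_{|\xi|=1}\Lip(\xi\cdot f)$. Applying
(i) to $\xi\cdot f$ for a countable dense set of $\xi$, we get
$c_0(\Lip f)^2\le\|G\|$. Thus $\tr G\le(\Lambda/c_0)\|G\|$ almost everywhere. The
same is true for $Tf$, whenever $T$ is a rational $m\times m$ matrix. By continuity,
for almost every $x$ and all real $T$,
$$\tr(TG(x)T^t)\le(\Lambda/c_0)\|TG(x)T^t\|.$$
It remains to choose an invertible $T$ for which $TG(x)T^t$ is an orthogonal
projection.
\end{proof}

We can now prove the theorem. As in \cite{ch,ke}, the charts are maximal independent
families of Lipschitz functions.

\begin{proof}[Proof of Theorem \ref{t3.1}]
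Let $Z$ be a Borel set of positive measure. Let $k\ge0$ be the largest integer for
which there is a bounded Lipschitz map
$\varphi=(\varphi^1,\dots,\varphi^k):\cx\to\rr^k$ such that
$A\equiv(\Gamma(\varphi^i,\varphi^l))_{i,l}$ is invertible on a subset of $Z$ of
positive measure. By Lemma \ref{l3.3}(ii), $k\le\Lambda/c_0$. Choose $U\subset Z$ of
positive measure on which $A^{-1}$ exists and is bounded. Since $Z$ was arbitrary,
a maximal disjoint family of such sets $U$ is countable and covers almost all of
$\cx$. We fix one pair $(U,\varphi)$.

For a Lipschitz function $f$, define
$\nabla f\equiv A^{-1}(\Gamma(f,\varphi^i))_{i\le k}$ on $U$. By the maximality of
$k$, the matrix of $\Gamma$ on $(\varphi^1,\dots,\varphi^k,f)$ is singular almost
everywhere on $U$. That is, $\Gamma(f)=\langle A\nabla f,\nabla f\rangle$ there.
Hence, for each $\xi\in\rr^k$,
\begin{equation}\label{3.4}
\Gamma(f-\xi\cdot\varphi)=\langle A(\nabla f-\xi),\nabla f-\xi\rangle
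\qquad\text{almost everywhere on } U.
\end{equation}
Suppose that $k=0$. Then every Lipschitz function has vanishing symbol on $U$. Take
a regular density point $x$ of $U$ and $f\equiv d(x,\cdot)$. We have
$m_{B(x,r)}(\Gamma(f))\to0$, so $\Lip f(x)=0$ by Lemma \ref{l3.2}. But $\cx$ has no
isolated points, so $\Lip f(x)=1$. Thus $k\ge1$.

Let $F:\cx\to Y$ be as in (i). Since the assertion is local, we may assume that $F$
is bounded. Passing to the closed span of $F(\cx)$, we may also assume that $Y$ is
separable. For $g\in L^1(\cx;\rr)$ and $i\le k$, consider the linear functional
$$\ell\mapsto\int_\cx g\,\Gamma(\ell\circ F,\varphi^i)\,d\mu,\qquad\ell\in Y^*.$$
Its norm is at most $\Lambda\LIP(F)\LIP(\varphi^i)\|g\|_1$, and it is sequentially
weak $*$ continuous by Proposition \ref{p2.1}(ii). Since $Y$ is separable, it is
given by an element $T_ig$ of $Y$. By the Radon--Nikod\'ym property, the bounded
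operator $T_i:L^1(\cx;\rr)\to Y$ has the form $T_ig=\int gH_i\,d\mu$ with a strongly
measurable bounded map $H_i:\cx\to Y$. Thus
$\Gamma(\ell\circ F,\varphi^i)=\ell\circ H_i$ almost everywhere, for each $\ell$.
Define on $U$
$$DF(x)\xi\equiv\sum_{i,l}\xi_i\,(A^{-1})_{il}(x)H_l(x),\qquad\xi\in\rr^k.$$
Identifying $\rr^k$ with its dual, we have $\nabla(\ell\circ F)=\ell\circ DF$ almost
everywhere on $U$, for each $\ell$.

Let $x\in U$ be a regular point that is a density point of $U$ and a Lebesgue point
of $\chi_UDF$. Set $R\equiv F-DF(x)\varphi$. If $\|\ell\|\le1$, then by \eqref{3.4}
and \eqref{2.8},
$$\Gamma(\ell\circ R)\le C\|DF-DF(x)\|^2\chi_U+C\chi_{\cx\setminus U}
\qquad\text{almost everywhere},$$
with $C$ independent of $\ell$. So $m_{B(x,r)}(\Gamma(\ell\circ R))\to0$ as $r\to0$,
uniformly in $\ell$. The functions $\ell\circ R$ are uniformly Lipschitz, and the
radius $r_1$ in Lemma \ref{l3.2} does not depend on the function. That lemma
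therefore gives
$$\|R(y)-R(x)\|=\sup_{\|\ell\|\le1}|\ell(R(y))-\ell(R(x))|=o(d(x,y)).$$
This proves the existence of the differential. By Proposition \ref{p2.1}(v), at
almost every $x\in U$ we have
$\Lambda[\Lip(\xi\cdot\varphi)(x)]^2\ge\langle A(x)\xi,\xi\rangle$ for all rational
$\xi$, and hence for all $\xi$. Since $A(x)$ is positive definite, the differential
is unique. This proves (i).

For $Y=\rr$ we have shown that $Df=\nabla f$, and so
$\Gamma(f)=\langle A\,Df,Df\rangle$. Now (ii) follows from Proposition
\ref{p2.1}(i) and (v) and Lemma \ref{l3.3}(i).
\end{proof}

\section{Heat kernel characterizations of rectifiable sets}\label{s4}

In this section $\mu$ is a nonzero Radon measure on $\rr^N$, $d$ is the Euclidean
metric, $s>0$, and $\ch^s$ is the $s$-dimensional Hausdorff measure. For an integer
$s$, a set is {\it $s$-rectifiable} if $\ch^s$-almost all of it is covered by
countably many Lipschitz images of $\rr^s$. The measure $\mu$ is $s$-rectifiable if
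$\mu\ll\ch^s$ and $\mu$ is concentrated on such a set.

For an open set $O$, let $N_O(\lambda)$ be the supremum of the dimensions of the
subspaces of $\cf$ whose elements $v$ vanish outside $O$ and satisfy
$\ce(v)\le\lambda\|v\|_2^2$. Then $N_O(\lambda)\le N(\lambda)$, where
$N(\lambda)\equiv N_{\rr^N}(\lambda)$ is the rank of the spectral projection
$\chi_{[0,\lambda]}(L)$.

\begin{thm}\label{t4.1}
Suppose that
\begin{equation}\label{4.1}
0<\limsup_{r\to0}r^{-s}\mu(B(x,r))<\infty\qquad\text{for $\mu$-almost every } x.
\end{equation}
Let $L$ be a nonnegative self-adjoint operator on $L^2(\mu)$ that satisfies
{\rm(DG)} or, more generally, is of second order. If
\begin{equation}\label{4.2}
\liminf_{\lambda\to\infty}\lambda^{-s/2}N_B(\lambda)<\infty\qquad
\text{for every ball } B,
\end{equation}
then $s$ is an integer and $\mu$ is $s$-rectifiable.
\end{thm}

Condition \eqref{4.1} holds for the restriction of $\ch^s$ to any Borel set of
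positive finite measure \cite[Theorem 6.2]{ma}. For such sets there is a converse.

\begin{thm}\label{t4.2}
Let $E\subset\rr^N$ be a Borel set with $0<\ch^s(E)<\infty$. The following are
equivalent.

{\rm(a)} The number $s$ is an integer and $E$ is $s$-rectifiable.

{\rm(b)} There are a Borel set $\cx$ with $E\subset\cx\subset\rr^N$ and
$\ch^s(\cx)<\infty$, and a nonnegative self-adjoint operator on $L^2(\cx,\ch^s)$,
whose heat kernel satisfies
$$|p_t(x,y)|\le Ct^{-s/2}\exp\Big\{-\frac{|x-y|^2}{Ct}\Big\}\qquad\text{for all } t>0.$$

{\rm(c)} There are such a set $\cx$ and a nonnegative self-adjoint operator on
$L^2(\cx,\ch^s)$ that satisfies {\rm(DG)} and has $N(\lambda)=O(\lambda^{s/2})$ as
$\lambda\to\infty$.
\end{thm}

\begin{rem}\label{r4.1}
(i) One cannot always take $\cx=E$. Let $E\subset\rr$ be compact and nowhere dense,
of positive length. For $a\notin E$, the function $\chi_{(-\infty,a)}$ agrees on $E$
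with a Lipschitz function. By Proposition \ref{p2.1}(i) and (vi), it commutes with
every operator of second order on $L^2(E)$. Such an operator is therefore a
multiplication operator, and $N(\lambda)=\infty$ for large $\lambda$.

(ii) Theorems \ref{t3.1}(i) and \ref{t4.1} also hold for systems, that is, for
operators on $L^2(\cx;\cc^m)$. In that case the weak limit of $G_t(f,g)$ is
multiplication by a Hermitian matrix, which is nonnegative when $f=g$. Define
$\Gamma(f,g)$ as its trace. Then Proposition \ref{p2.1} holds with $m\Lambda$ in
place of $\Lambda$ and with ``$\le$'' in \eqref{2.4}, and only this inequality is
used in the proofs of those two statements.
\end{rem}

Let $L$ be of second order, and set $A\equiv(\Gamma(x_i,x_j))_{i,j\le N}$, where the
$x_i$ are the coordinate functions. By Proposition \ref{p2.1},
$0\le A\le\Lambda I$ almost everywhere, and
$$\Gamma(\phi,\psi)=\langle A\nabla\phi,\nabla\psi\rangle$$
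for all Lipschitz functions $\phi,\psi$ of class $C^1$; here $\nabla$ is the
Euclidean gradient. We prove Theorem \ref{t4.1} by bounding the rank of $A$ from
both sides. Lemma \ref{l4.1} gives the lower bound, and it is here that the linear
structure of $\rr^N$ meets the spectrum. For diffusions, an upper bound for the
rank of the energy in terms of the spectral dimension is proved in \cite{cm}.

\begin{lem}\label{l4.1}
Assume \eqref{4.1}. If $\rank A=k<s$ on a set $Z$ of positive measure, then there is
a ball $B$ such that $\lambda^{-s/2}N_B(\lambda)\to\infty$ as $\lambda\to\infty$.
\end{lem}

\begin{proof}
After shrinking $Z$, we may assume that it is compact, that
$\mu(B(x,r))\le C_Zr^s$ for $x\in Z$ and $r\le1$, and that $1\le|u|\le2$ on $Z$ for
some $u\in D(L)$. Let $B$ be a ball containing $Z$, and fix $\ez\in(0,1)$.

We approximate the range of $A(x)$ by the members of a fine finite net of $k$-planes
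through the origin. This gives finitely many disjoint compact sets $Z_l\subset Z$ of
positive measure and $k$-planes $W_l$ such that $\sum_l\mu(Z_l)\ge\mu(Z)/2$ and
\begin{equation}\label{4.3}
\langle A(x)\xi,\xi\rangle\le\ez^2|\xi|^2\qquad\text{for } x\in Z_l
\text{ and }\xi\perp W_l .
\end{equation}

Fix $l$ and a small $r>0$. Tile $\rr^N$ by a grid of half-open boxes with $k$ sides
of length $r$ parallel to $W_l$ and $N-k$ sides of length $\ez r$ orthogonal to it.
For each box $Q$ that meets $Z_l$, choose $\phi_Q\in C^1(\rr^N)$ with
$\chi_Q\le\phi_Q\le\chi_{2Q}$, whose derivatives are $\ls1/r$ along $W_l$ and
$\ls1/(\ez r)$ in all directions. Then $\Gamma(\phi_Q)\ls(\ez r)^{-2}\chi_{2Q}$
almost everywhere, while \eqref{4.3} gives $\Gamma(\phi_Q)\ls r^{-2}\chi_{2Q}$ on
$Z_l$. The boxes $2Q$ have bounded overlap, so \eqref{2.4} yields
$$\sum_Q\ce(\phi_Qu)\ls\frac{\mu(Z_l)}{r^2}
+\frac1{(\ez r)^2}\int_{0<\dist(x,Z_l)\le2\sqrt Nr}|u|^2\,d\mu+\|u\|_2\|Lu\|_2 .$$
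The integral tends to $0$ with $r$. Hence, for all sufficiently small $r$,
$$\sum_Q\ce(\phi_Qu)\le C_3r^{-2}\mu(Z_l),$$
where $C_3$ depends only on $N$ and $\Lambda$.

Call $Q$ good if $\mu(Q\cap Z_l)>0$ and
$\ce(\phi_Qu)\le2C_3r^{-2}\mu(Q\cap Z_l)$. The good boxes contain at least half of
the mass of $Z_l$, and each of them satisfies
$\ce(\phi_Qu)\le2C_3r^{-2}\|\phi_Qu\|_2^2$. A box is covered by $C\ez^{-k}$ cubes of
side $\ez r$, so $\mu(Q\cap Z_l)\ls C_Z\ez^{s-k}r^s$. There are therefore at least
$c\,\ez^{k-s}r^{-s}\mu(Z_l)$ good boxes, with $c$ independent of $\ez$, $r$ and $l$.

Among them, keep those in the most populous residue class of the grid modulo $3$.
The doubles of the boxes kept are at positive distances from each other. For small
$r$, this is also true for boxes belonging to different $l$, and all the doubles lie
in $B$. The corresponding functions $\phi_Qu$ are orthogonal in $L^2(\mu)$ and, by
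Proposition \ref{p2.1}(vi), also with respect to $\ce$. Thus
$$N_B(2C_3r^{-2})\ge c\,\ez^{k-s}r^{-s}\mu(Z)$$
for all sufficiently small $r$. It follows that
$\liminf_{\lambda\to\infty}\lambda^{-s/2}N_B(\lambda)\ge c\,\ez^{k-s}$ with $c>0$
independent of $\ez$. We conclude by letting $\ez\to0$.
\end{proof}

For the upper bound we use the following result of De Philippis and Rindler
\cite[Corollary 1.12]{dr}.

\begin{lem}\label{l4.2}
Let $T_1,\dots,T_k$ be finite $\rr^k$-valued measures on $\rr^k$ whose divergences
are finite measures. Let $\nu$ be a Radon measure such that $\nu\ll|T_i|$ for all
$i$, and such that the vectors $dT_i/d|T_i|$ span $\rr^k$ at $\nu$-almost every
point. Then $\nu$ is absolutely continuous with respect to Lebesgue measure.
\end{lem}

The next lemma concerns derivations only, and its ingredients are known. The
approximation of derivations by normal currents goes back to Schioppa \cite{sch}
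(see also \cite{am}), and the use of Lemma \ref{l4.2} after a projection comes from
\cite{dmr}. We include a direct proof. We write $\pi_W$ for the orthogonal
projection onto $W$.

\begin{lem}\label{l4.3}
Let $k\ge1$, and let $Z$ be a compact set with $\mu(Z)>0$ on which $\rank A\ge k$.
Then $\ch^k(\pi_W(Z))>0$ for all $W$ in a nonempty open set of $k$-planes. In
particular, $\ch^k(Z)>0$.
\end{lem}

\begin{proof}
Choose a matrix $A_0$ of rank at least $k$ in the essential range of $A|_Z$. The
$k$-planes $W$ for which $\pi_WA_0$ maps onto $W$ form a nonempty open set. Fix one
of them, identify it with $\rr^k$, and write $\pi\equiv\pi_W$. Choose
$v_i\in\rr^N$ with $\pi A_0v_i=e_i$ for $i\le k$, where $e_1,\dots,e_k$ is the
standard basis. Let $\ez\equiv1/(4k)$. The set
$$Z'\equiv\{x\in Z:\ |\pi A(x)v_i-e_i|\le\ez\text{ for all } i\le k\}$$
has measure $b>0$. Let $\nu$ and $S_i$ be the images under $\pi$ of the measures
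$\chi_{Z'}\mu$ and $(\pi Av_i)\chi_{Z'}\mu$. Then $S_i-e_i\nu$ has total variation
at most $\ez b$, and for $\phi\in C_c^1(\rr^k)$,
$$\int\nabla\phi\cdot dS_i=\int_{Z'}\Gamma(\phi\circ\pi,\,v_i\cdot x)\,d\mu .$$

We claim that there is $C$ such that
\begin{equation}\label{4.4}
\Big|\int\nabla\phi\cdot dS_i\Big|\le\ez b\|\nabla\phi\|_\infty+C\|\phi\|_\infty
\qquad\text{for all }\phi\in C^1_c(\rr^k).
\end{equation}
If not, there are $\phi_j$ with $\|\nabla\phi_j\|_\infty=1$ for which the left side
exceeds $\ez b+j\|\phi_j\|_\infty$. Then $\phi_j\to0$ uniformly, and this
contradicts Proposition \ref{p2.1}(ii).

By \eqref{4.4} and the theorems of Hahn--Banach and Riesz, there are a vector
measure $R_i$ of total variation at most $\ez b$ and a finite signed measure
$\tau_i$ such that
$$\int\nabla\phi\cdot dS_i=\int\nabla\phi\cdot dR_i+\int\phi\,d\tau_i .$$
So $T_i\equiv S_i-R_i$ has divergence $-\tau_i$, and $T_i-e_i\nu$ has total
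variation at most $2\ez b$. Let $g_i$ be the density of the part of $T_i$ that is
absolutely continuous with respect to $\nu$. Then
$\int\sum_i|g_i-e_i|\,d\nu\le b/2$, so the set
$O\equiv\{\sum_i|g_i-e_i|<1\}$ has $\nu(O)\ge b/2$. On $O$ the vectors $g_i$ form a
basis. Hence $\chi_O\nu\ll|T_i|$, and $dT_i/d|T_i|=g_i/|g_i|$ at $\nu$-almost every
point of $O$. By Lemma \ref{l4.2}, the nonzero measure $\chi_O\nu$ is absolutely
continuous. Since it is concentrated on $\pi(Z)$, we get $\ch^k(\pi(Z))>0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t4.1}]
Let $k\equiv\lceil s\rceil$. By \eqref{4.2} and Lemma \ref{l4.1}, $\rank A\ge k$
almost everywhere. By \eqref{4.1} and \cite[Theorem 6.9]{ma}, $\mu\ll\ch^s$ and
$\mu$ is concentrated on a countable union of Borel sets $E_j$ with
$\ch^s(E_j)<\infty$. Some $E_j$ contains a compact set $Z$ with $\mu(Z)>0$, and
Lemma \ref{l4.3} gives $\ch^k(Z)>0$. Since $\ch^s(Z)<\infty$, we conclude that
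$s=k$.

If $k=N$, there is nothing more to prove. Otherwise, split $E_j$ into a
$k$-rectifiable part and a purely $k$-unrectifiable part
\cite[Theorem 15.6]{ma}. Suppose that the second part contains a compact set $Z$
with $\mu(Z)>0$. The Besicovitch--Federer theorem \cite[Theorem 18.1]{ma} states
that a purely $k$-unrectifiable set of finite $\ch^k$ measure has projections of
measure zero on almost all $k$-planes. This contradicts Lemma \ref{l4.3}. Hence
$\mu$ is concentrated on the rectifiable parts of the sets $E_j$.
\end{proof}

To pass from kernel bounds to \eqref{4.2}, we use the following standard estimate.

\begin{lem}\label{l4.4}
If $|p_t|\le Ct^{-s/2}$ for $0<t\le1$, then $N_O(\lambda)\ls\mu(O)\lambda^{s/2}$ for
all open sets $O$ and all $\lambda\ge1$.
\end{lem}

\begin{proof}
Let $t\equiv1/(2\lambda)$. We have
$\|P_t\|_{L^2\to L^\infty}^2=\|P_{2t}\|_{L^1\to L^\infty}\ls\lambda^{s/2}$. So the
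squared Hilbert--Schmidt norm of $\chi_OP_t$, and hence that of $P_t\chi_O$, is
$\ls\mu(O)\lambda^{s/2}$. On the other hand, each unit vector $v$ with
$\ce(v)\le\lambda$ satisfies $\|P_tv\|_2^2\ge e^{-1}$ by Jensen's inequality. We sum
this over an orthonormal family of such vectors that vanish outside $O$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t4.2}]
The implication (c)$\Rightarrow$(a) is Theorem \ref{t4.1} for the measure
$\chi_\cx\ch^s$.

Assume (b). Lemma \ref{l4.4} gives $N(\lambda)=O(\lambda^{s/2})$. To obtain (DG), we
argue as Coulhon and Sikora do in \cite{cs}. Let $v_1,v_2$ be unit vectors supported
in sets at distance $D>0$. They are integrable, since $\ch^s(\cx)<\infty$. The
function $H(z)\equiv\langle e^{-L/z}v_1,v_2\rangle$ is holomorphic and bounded by
$1$ for $\re z>0$. By (b), $e^{\gamma z}H(z)$ is bounded on the positive axis, where
$\gamma\equiv D^2/(2C)$. The Phragm\'en--Lindel\"of theorem, used first in the two
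quadrants and then in the half-plane, gives $|H(z)|\le e^{-\gamma\re z}$. Taking
$z=1/t$, we obtain (DG), and so (c) holds.

Finally, assume (a). Call a set $D$ a disc if, in some orthonormal coordinates, it
is the graph of a $1$-Lipschitz $C^1$ map over a closed ball of $\rr^s$. Almost all
of $E$ is covered by countably many $C^1$ submanifolds of dimension $s$
\cite[Theorem 15.21]{ma}. By the density theorem on these submanifolds, almost every
point of $E$ lies in arbitrarily small discs $D$ with
$\ch^s(D)\le2\ch^s(D\cap E)$. Any disjoint family of such discs satisfies
$$\sum_j(\diam D_j)^s\ls\sum_j\ch^s(D_j)\le2\ch^s(E)<\infty .$$
Vitali's theorem for Hausdorff measures \cite[Theorem 1.10]{fa} provides a disjoint
family for which either the sum on the left diverges or the discs cover almost all
of $E$. So the second case occurs. Set $\cx\equiv E\cup\bigcup_jD_j$.

Let $\Psi_j:B_j\to D_j$ be the graph parametrization, and let $J_j\ge1$ be its
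Jacobian. The map $v\mapsto J_j^{1/2}\,v\circ\Psi_j$ is unitary from
$L^2(D_j,\ch^s)$ onto $L^2(B_j)$. Let $L_j$ correspond under this map to the
Dirichlet Laplacian of the ball $B_j$, and set $L\equiv\bigoplus_jL_j$. The
Dirichlet heat kernel is dominated by the free one, and $\Psi_j$ is $2$-Lipschitz.
Hence
$$0\le p_t(x,y)\le(4\pi t)^{-s/2}e^{-|x-y|^2/(16t)},$$
which proves (b).
\end{proof}

\section{Applications and examples}\label{s5}

We first apply the results of Sections \ref{s3} and \ref{s4} to two standard classes
of spaces of homogeneous type, and then test the sharpness of the hypotheses.

\subsection{Ahlfors regular sets}

A closed set $\cx\subset\rr^N$ with more than one point is Ahlfors $s$-regular if
$\ch^s(\cx\cap B(x,r))\sim r^s$ for $x\in\cx$ and $0<r<\diam\cx$. With the measure
$\ch^s$, such a set is an RD-space in the sense of \cite[Definition 2.1]{yz}.

\begin{cor}\label{c5.1}
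Let $\cx\subset\rr^N$ be Ahlfors $s$-regular. If some nonnegative self-adjoint
operator on $L^2(\cx,\ch^s)$ satisfies \eqref{1.1}, or merely $({\rm H}_\delta)$
with $\delta>2$, then $s$ is an integer and $\cx$ is $s$-rectifiable.
\end{cor}

\begin{proof}
The operator is of second order by Lemma \ref{l2.1}(i), and $|p_t|\ls t^{-s/2}$ for
$t\le1$. Now use Lemma \ref{l4.4} and Theorem \ref{t4.1}.
\end{proof}

Thus theorems about self-adjoint operators that assume \eqref{1.1} are vacuous on the
Sierpi\'nski gasket and carpet, on the von Koch curve and on the four-corner Cantor
set. The same is true of their unbounded versions. On these the spaces
$H^1_\rho(\cx)$ of \cite{yz} are defined, but no family $T_t=e^{-t^2L}$ with $L$
nonnegative and self-adjoint satisfies assumption (i) of \cite[Theorem 4.2]{yz} with
decay exponent $\delta_2>2$.

\subsection{Doubling measures in $\rr^N$}

The next result needs neither regularity of the measure nor connectedness.

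\begin{cor}\label{c5.2}
Let $\cx\subset\rr^N$, with the Euclidean metric and a measure $\mu$, be a space of
homogeneous type. Suppose that some nonnegative self-adjoint operator on $L^2(\cx)$
satisfies $({\rm H}_\delta)$ with $\delta>2$, and let $A$ be its matrix from Section
\ref{s4}. Then, for almost every $x$,
$$\lim_{r\to0}\frac{\log\mu(B(x,r))}{\log r}=\rank A(x).$$
In particular, the local dimension of $\mu$ exists and is an integer almost
everywhere. If $\cx=\rr^N$, then $\mu$ is absolutely continuous and
$c_0I\le A\le\Lambda I$ almost everywhere.
\end{cor}

\begin{proof}
Let $\cx_k\equiv\{\rank A=k\}$. If $k\ge1$, then Lemma \ref{l4.3} shows that
$\chi_{\cx_k}\mu\ll\ch^k$. The set where $\limsup_{r\to0}r^{-k}\mu(B(x,r))=\infty$
is $\ch^k$-null. So the lower local dimension is at least $k$ almost everywhere on
$\cx_k$. For $k=0$ this is trivial.

Let $x\in\cx_k$ be a regular Lebesgue point of $A$, and let $\ez\in(0,1)$. Apply
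Proposition \ref{p3.1} to the functions $y\mapsto\xi\cdot y$, where $\xi$ runs
through an orthonormal basis of $\ker A(x)$. We find that, for all small $r$, the
set $\cx\cap B(x,r)$ is covered by $C\ez^{-k}$ sets of diameter less than $\ez r$,
where $C$ depends only on $M$ and $N$. Let $Y_j$ be the set of $x\in\cx_k$ with
$|x|\le j$ for which this holds for all $r\le1/j$. Iterating the covering, we see
that $Y_j$ has upper box dimension at most $a\equiv k+\log C/\log(1/\ez)$.

Let $a<a'<a''$. For large $i$, cover $Y_j$ by at most $2^{ia'}$ balls of radius
$2^{-i}$. Those of measure less than $2^{-ia''}$ have total measure at most
$2^{-i(a''-a')}$. By the Borel--Cantelli lemma, the upper local dimension is at most
$a''$ almost everywhere on $Y_j$. Letting $a''\to a$, $j\to\infty$ and then
$\ez\to0$, we obtain the first assertion.

If $\cx=\rr^N$, then Lemma \ref{l3.3}(i), applied to linear functions, gives
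$A\ge c_0I$. Hence $\cx_N$ has full measure, and $\mu\ll\ch^N$.
\end{proof}

So the weighted Lebesgue measures, which appear in \cite[Section 5.2]{yz}, are the
only doubling measures on $\rr^N$ for which \eqref{1.1} can hold.

\subsection{Heat kernels with decay of order two}

The condition $\delta>2$ is sharp in Theorem \ref{t3.1} and in Corollaries
\ref{c5.1} and \ref{c5.2}. This is shown by the familiar hierarchical Laplacian.

\begin{prop}\label{p5.1}
Every space of homogeneous type carries a nonnegative self-adjoint operator that
satisfies $({\rm H}_2)$.
\end{prop}

\begin{proof}
Take a system of dyadic cubes \cite{chr}, so that for some $\kappa\in(0,1)$ each
cube of generation $k$ has diameter $\ls\kappa^k$ and contains a ball of radius
$\gs\kappa^k$. Let $E_k$ be the operator of averaging over the cubes of generation
$k\ge0$. Set $\lambda_0\equiv0$, $\lambda_k\equiv\kappa^{-2k}$ for $k\ge1$, and
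$L\equiv\sum_{k\ge1}\lambda_k(E_k-E_{k-1})$. Then
$$P_t=\sum_{k\ge0}(e^{-t\lambda_k}-e^{-t\lambda_{k+1}})E_k,\qquad
0\le p_t(x,y)\ls\sum_{k\ge0:\ d(x,y)\ls\kappa^k}
\frac{t\kappa^{-2k}e^{-t\lambda_k}}{V_{\kappa^k}(x)}.$$
Let $R\equiv\sqrt t+d(x,y)$. The terms with $\kappa^k\ge\sqrt t$ have
$\kappa^k\gs R$, and their sum is $\ls t/(R^2V_R(x))$. The other terms occur only
when $R\sim\sqrt t$, and by \eqref{2.1} their sum is $\ls1/V_{\sqrt t}(x)$.
\end{proof}

\subsection{Fractals with a logarithmic loss in the eigenvalue bound}

Theorem \ref{t4.1} is not a statement about dimensions. For an operator with finite
propagation speed, the spectral dimension can equal a non-integer Hausdorff
dimension. The example below is a flattened planar version of the spaces of Laakso
\cite{la}, and its Laplacian is decomposed as in Barlow and Evans \cite{bev}.

\begin{prop}\label{p5.2}
For every $s\in(1,2)$ there are a compactly supported probability measure $\mu$ on
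$\rr^2$ satisfying \eqref{4.1}, and a nonnegative self-adjoint operator on
$L^2(\mu)$ satisfying {\rm(DG)}, such that
$N(\lambda)\ls\lambda^{s/2}(\log\lambda)^{4(s-1)}$ for $\lambda\ge2$.
\end{prop}

\begin{proof}
For $j\ge1$ let $h_j\equiv2^{-j/(s-1)}$, so that $h_j>\sum_{i>j}h_i$. Choose
$w_j\in[j^2h_j,2j^2h_j]$ such that the numbers $h_j/w_j$ are linearly independent
over the rationals. Choose a nonincreasing sequence of integer powers of two
$r_j\le1$ with $r_j\sim j^4h_j$. Give $\Omega\equiv\{0,1\}^{\nn}$ the uniform
product measure, and define, for $x\in[0,1]$ and $\omega\in\Omega$,
$$\theta_j(x)\equiv\min\Big\{1,\frac{\dist(x,r_j\zz)}{w_j}\Big\},\qquad
F(x,\omega)\equiv\Big(x,\ \sum_{j\ge1}\omega_jh_j\theta_j(x)\Big).$$
Since $\sum_jh_j/w_j<2$, the map $F$ is $3$-Lipschitz in $x$. Let $\mu$ be the image
of $dx\,d\omega$ under $F$.

We first show that $F$ is injective outside a null set. The set $\{\theta_j<1\}$ has
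length $\ls j^{-2}$. So almost every $x$ belongs to one of the sets
$G_J\equiv\{x:\theta_j(x)=1\text{ for all } j>J\}$. Fixing
$\omega_1,\dots,\omega_J$ divides $G_J\times\Omega$ into $2^J$ pieces. On each piece
$F$ is injective, and the vertical sections of its image are translates of the
Cantor set $K_J\equiv\{\sum_{j>J}\omega_jh_j:\ \omega\in\Omega\}$. For two different
pieces, the sections over $x$ differ by the shift
$$S(x)\equiv\sum_{j\le J}(\omega_j-\omega_j')h_j\theta_j(x),$$
which is piecewise linear. On an interval where $S'=0$, the independence of the
slopes forces $\theta_j=1$ whenever $\omega_j\ne\omega'_j$. Then $|S|>\diam K_J$,
and the two sections are disjoint. Since $K_J$ has length zero, Fubini's theorem
shows that $K_J\cap(K_J+a)$ is null for the natural measure of $K_J$, for almost
every $a\in\rr$. So, on an interval where $S'\ne0$, the two sections overlap in a
null set for almost every $x$. This proves the claim, and it allows us to identify
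$L^2(\mu)$ with $L^2([0,1]\times\Omega)$.

The natural measure of $K_J$ gives mass $\ls r^{s-1}$ to intervals of length $r$.
Hence the restriction of $\mu$ to the image of a piece gives mass $\ls r^s$ to balls
of radius $r$. By the density theorem, the upper limit in \eqref{4.1} is finite
almost everywhere. It is positive, because
$\mu(B(F(x,\omega),5h_j))\ge h_j2^{-j}=h_j^s$.

Let $\cf$ consist of all $u\in H^1([0,1];L^2(\Omega))$ such that, for every $j$ and
every $x\in r_j\zz\cap[0,1]$, $u(x,\cdot)$ depends only on
$\omega_1,\dots,\omega_{j-1}$. Set
$\ce(u)\equiv\iint|\partial_xu|^2\,dx\,d\omega$. Decompose $L^2(\Omega)$ into the
constants and the spaces of $j$-th martingale differences, which have dimension
$2^{j-1}$. The grids $r_j\zz$ increase with $j$, so the condition on $u$ says that
its $j$-th component vanishes on $r_j\zz$. Thus $\ce$ is closed and densely defined.
Its operator is the direct sum of the Neumann Laplacian on $[0,1]$ and, for each
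$j\ge1$, of $2^{j-1}/r_j$ copies of the Dirichlet Laplacian on an interval of length
$r_j$. Consequently,
$$N(\lambda)\ls\sqrt\lambda\Big(1+\sum_{j:\ r_j\sqrt\lambda\ge\pi}2^j\Big).$$
Each index in this sum satisfies $2^{j/(s-1)}\ls j^4\sqrt\lambda$. Hence
$j\ls\log\lambda$ and $2^j\ls[\sqrt\lambda(\log\lambda)^4]^{s-1}$, which gives the
stated bound.

It remains to check (DG). Let $\psi\in\Lip_b(\rr^2)$ and $g\equiv\psi\circ F$. For
$x\in r_j\zz$, the point $F(x,\omega)$ depends only on
$\omega_1,\dots,\omega_{j-1}$. So multiplication by $e^{\pm g}$ preserves $\cf$, and
$$\re\ce(e^{-g}u,e^gu)=\ce(u)-\iint|\partial_xg|^2|u|^2\,dx\,d\omega
\ge-9\LIP(\psi)^2\|u\|_2^2 .$$
Differentiating $\|e^gP_tv\|_2^2$ in $t$, we obtain
$\|e^gP_te^{-g}\|\le\exp\{9\LIP(\psi)^2t\}$. For sets $E_1,E_2$ at distance $D$, the
choice $\psi\equiv\frac D{18t}\min\{\dist(\cdot,E_2),D\}$ then gives
$\|\chi_{E_1}P_t\chi_{E_2}\|\le e^{-D^2/(36t)}$.
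\end{proof}

\begin{thebibliography}{99}\small

\bibitem{am} G. Alberti and A. Marchese, On the differentiability of Lipschitz
functions with respect to measures in the Euclidean space, Geom. Funct. Anal. 26
(2016), 1--66.

\bibitem{ar} D. G. Aronson, Bounds for the fundamental solution of a parabolic
equation, Bull. Amer. Math. Soc. 73 (1967), 890--896.

\bibitem{az} J. Azzam, Poincar\'e inequalities and uniform rectifiability, Rev. Mat.
Iberoam. 37 (2021); arXiv:1908.06420.

\bibitem{bev} M. T. Barlow and S. N. Evans, Markov processes on vermiculated spaces,
in: Random Walks and Geometry, de Gruyter, Berlin, 2004, 337--348.

\bibitem{ba} D. Bate, Structure of measures in Lipschitz differentiability spaces,
J. Amer. Math. Soc. 28 (2015), 421--482.

\bibitem{bl} D. Bate and S. Li, Differentiability and Poincar\'e-type inequalities in
metric measure spaces, Adv. Math. 333 (2018), 868--930.

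\bibitem{be} M. V. Berry, Distribution of modes in fractal resonators, in: Structural
Stability in Physics, Springer, Berlin, 1979, 51--53.

\bibitem{ca} G. Carron, In\'egalit\'es isop\'erim\'etriques de Faber--Krahn et
cons\'equences, in: S\'emin. Congr. 1, Soc. Math. France, Paris, 1996, 205--232.

\bibitem{ch} J. Cheeger, Differentiability of Lipschitz functions on metric measure
spaces, Geom. Funct. Anal. 9 (1999), 428--517.

\bibitem{ck} J. Cheeger and B. Kleiner, Differentiability of Lipschitz maps from
metric measure spaces to Banach spaces with the Radon--Nikod\'ym property, Geom.
Funct. Anal. 19 (2009), 1017--1028.

\bibitem{cm} A. Chen and M. Murugan, Bounding martingale dimension by spectral
dimension, arXiv:2610.39312.

\bibitem{chr} M. Christ, A $T(b)$ theorem with remarks on analytic capacity and the
Cauchy integral, Colloq. Math. 60/61 (1990), 601--628.

\bibitem{cw} R. R. Coifman and G. Weiss, Extensions of Hardy spaces and their use in
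analysis, Bull. Amer. Math. Soc. 83 (1977), 569--645.

\bibitem{cs} T. Coulhon and A. Sikora, Gaussian heat kernel upper bounds via the
Phragm\'en--Lindel\"of theorem, Proc. Lond. Math. Soc. 96 (2008), 507--544.

\bibitem{da} E. B. Davies, Heat Kernels and Spectral Theory, Cambridge Univ. Press,
Cambridge, 1989.

\bibitem{dmr} G. De Philippis, A. Marchese and F. Rindler, On a conjecture of
Cheeger, in: Measure Theory in Non-Smooth Spaces, De Gruyter Open, Warsaw, 2017,
145--155.

\bibitem{dr} G. De Philippis and F. Rindler, On the structure of $\mathcal A$-free
measures and applications, Ann. of Math. 184 (2016), 1017--1039.

\bibitem{dos} X. T. Duong, E. M. Ouhabaz and A. Sikora, Plancherel-type estimates and
sharp spectral multipliers, J. Funct. Anal. 196 (2002), 443--485.

\bibitem{dy} X. T. Duong and L. Yan, Duality of Hardy and BMO spaces associated with
operators with heat kernel bounds, J. Amer. Math. Soc. 18 (2005), 943--973.

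\bibitem{dz} J. Dziuba\'nski and J. Zienkiewicz, Hardy space $H^1$ associated to
Schr\"odinger operator with potential satisfying reverse H\"older inequality, Rev.
Mat. Iberoam. 15 (1999), 279--296.

\bibitem{erz} A. F. M. ter Elst, D. W. Robinson and Y. Zhu, Positivity and strong
ellipticity, Proc. Amer. Math. Soc. 134 (2006), 707--714.

\bibitem{eb} S. Eriksson-Bique, Characterizing spaces satisfying Poincar\'e
inequalities and applications to differentiability, Geom. Funct. Anal. 29 (2019),
119--189.

\bibitem{em} S. Eriksson-Bique and M. Murugan, Martingale and analytic dimensions,
arXiv:2609.38583.

\bibitem{fa} K. J. Falconer, The Geometry of Fractal Sets, Cambridge Univ. Press,
Cambridge, 1985.

\bibitem{gr} A. Grigor'yan, Heat kernel upper bounds on a complete non-compact
manifold, Rev. Mat. Iberoam. 10 (1994), 395--452.

\bibitem{hlmmy} S. Hofmann, G. Lu, D. Mitrea, M. Mitrea and L. Yan, Hardy spaces
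associated to non-negative self-adjoint operators satisfying Davies--Gaffney
estimates, Mem. Amer. Math. Soc. 214 (2011), no. 1007.

\bibitem{ke} S. Keith, A differentiable structure for metric measure spaces, Adv.
Math. 183 (2004), 271--315.

\bibitem{kl} J. Kigami and M. L. Lapidus, Weyl's problem for the spectral
distribution of Laplacians on p.c.f. self-similar fractals, Comm. Math. Phys. 158
(1993), 93--125.

\bibitem{kz} P. Koskela and Y. Zhou, Geometry and analysis of Dirichlet forms, Adv.
Math. 231 (2012), 2755--2801.

\bibitem{la} T. J. Laakso, Ahlfors $Q$-regular spaces with arbitrary $Q>1$ admitting
weak Poincar\'e inequality, Geom. Funct. Anal. 10 (2000), 111--123.

\bibitem{le} Y.-T. Lee, Infinite propagation speed for wave solutions on some p.c.f.
fractals, arXiv:1111.2938.

\bibitem{ma} P. Mattila, Geometry of Sets and Measures in Euclidean Spaces, Cambridge
Univ. Press, Cambridge, 1995.

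\bibitem{sc92} L. Saloff-Coste, A note on Poincar\'e, Sobolev, and Harnack
inequalities, Internat. Math. Res. Notices 1992, no. 2, 27--38.

\bibitem{sch} A. Schioppa, Metric currents and Alberti representations, J. Funct.
Anal. 271 (2016), 3007--3081.

\bibitem{si} B. Simon, Semiclassical analysis of low lying eigenvalues. I, Ann. Inst.
H. Poincar\'e Sect. A 38 (1983), 295--308.

\bibitem{st} K.-T. Sturm, Analysis on local Dirichlet spaces. III. The parabolic
Harnack inequality, J. Math. Pures Appl. 75 (1996), 273--297.

\bibitem{we} N. Weaver, Lipschitz algebras and derivations. II. Exterior
differentiation, J. Funct. Anal. 178 (2000), 64--112.

\bibitem{yz} D. Yang and Y. Zhou, Localized Hardy spaces $H^1$ related to admissible
functions on RD-spaces and applications to Schr\"odinger operators, Trans. Amer.
Math. Soc. 363 (2011), 1197--1239.

\end{thebibliography}

\end{document}
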